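\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\Vb}{\overline{V}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
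\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Turaev-Viro invariants of curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Turaev-Viro theory of any spherical fusion category has good reduction, in all genera at once, at every prime outside a finite set. It follows that the theory assigns invariants to curves over finite fields. These satisfy the Riemann hypothesis, and they determine the Turaev-Viro invariants of all surface bundles over the circle with fiber of genus at least two.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\C$ be a spherical fusion category. Balsam \cite{Ba2}, building on \cite{KB}, and Turaev and Virelizier \cite{TVi} proved that $Z_{TV,\C}$ and $Z_{RT,Z(\C)}$ agree on closed 3-manifolds. The two TQFTs are in fact isomorphic \cite{Ba3,TVi}. Write $V_g$ for their common state space on a closed surface of genus $g$. The mapping class group $\Mod_g$ acts on $V_g$, and the trace of a mapping class $\varphi$ is the invariant of its mapping torus $M_\varphi$.

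A curve $X$ over a finite field of characteristic $p$ is the arithmetic counterpart of a mapping torus, with Frobenius in the role of $\varphi$. If $\C$ comes from a finite group, the invariant of a 3-manifold is a weighted count of coverings, and such a count has an arithmetic meaning. This is the starting point of Kim's arithmetic Chern-Simons theory \cite{Kim} and of the arithmetic Dijkgraaf-Witten theory of \cite{HKM}. For a general category there are no coverings to count, and $X$ has neither a triangulation nor a surgery presentation. One would like to take the trace of Frobenius on $V_g$. For this, $V_g$ must first define a local system on the moduli space of curves in characteristic $p$. Grothendieck's specialization theorem provides one if $p$ does not divide the order of the $\ell$-adic monodromy group. That covers all but finitely many $p$ for a given genus, but typically only finitely many genera for a given $p$.

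In this paper we remove the dependence on the genus. We show that there is one integer $N$ such that, for every prime $p\nmid N$, the entire modular functor of $Z_{TV,\C}$ exists in characteristic $p$. We then give it a Frobenius structure, which is canonical on closed surfaces, and obtain a number $Z_{TV,\C}(X)$ for every curve $X$ of genus at least two over a large enough finite field. The eigenvalues of Frobenius are algebraic numbers of absolute value one, even if $\C$ is not unitary. The invariant of any mapping torus is an $\ell$-adic limit of the numbers $Z_{TV,\C}(X)$, with $p$ fixed. For a modular category, it follows that all the projective Reshetikhin-Turaev representations survive in characteristic $p$. This produces coverings, of moduli spaces and of every individual curve, that have good reduction with no assumption on the order of their Galois groups.

The closest earlier work is that of Godfard \cite{Go1,Go2}. He placed modular functors on smooth proper moduli stacks and used Ocneanu rigidity to prove that they are semisimple and carry Hodge structures. We use his formalism, and our Frobenius structure is the $\ell$-adic version of his argument. The passage from rigidity to a Frobenius structure is also familiar for a single rigid local system, see \cite{EG}. For categories coming from simple Lie algebras, genus zero blocks have geometric constructions \cite{BFM}; nothing of that kind is available for general $\C$. The new point here is uniform good reduction. Its proof starts from a degeneration argument in the spirit of the patching methods of Sa\"idi \cite{Sa} and Harbater and Stevenson \cite{HS}. This shows that inertia commutes with the braiding of particles on the surface. The surgery formula then shows that inertia acts by scalars, and a vector supplied by the state sum shows that the scalars are trivial.

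We do not prove that $Z_{TV,\C}(X)$ is independent of $\ell$, we do not give a state sum for it, and we do not treat number fields. Our integer $N$ is probably far from optimal.

The paper is arranged as follows. Section 1 collects the results that we quote. Section 2 contains the degeneration argument. In section 3 we deduce good reduction for spheres with marked points, and in section 4 for all surfaces. In section 5 we construct the Frobenius structure and prove the main theorem, Theorem~\ref{t:main}. The proofs of three lemmas are deferred to the appendix.

\section{Preliminaries}

Throughout, $\C$ is a spherical fusion category over $\CC$. Its Drinfeld center $Z(\C)$ is modular. The letters $Y,Y_i$ denote simple objects of $Z(\C)$, and $r$ is the order of its twist, which is finite by Vafa's theorem \cite{BK}.

\begin{theorem}[\cite{Ba2,Ba3,TVi}]\label{t:tvrt}
The TQFTs $Z_{TV,\C}$ and $Z_{RT,Z(\C)}$ are isomorphic. In particular, the latter has no anomaly.
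\end{theorem}

Let $V_g(Y_1,\dots,Y_n)$ be the state space of a surface of genus $g$ with $n$ labelled boundary circles. The mapping class group acts on it linearly, and $r$-th powers of Dehn twists act trivially.

For $2g-2+n>0$, let $\M_{g,n}$ be the stack over $\ZZ[1/r]$ of $r$-twisted stable curves \cite{Ol,Go1}. It classifies stable $n$-pointed curves of genus $g$, together with an $r$-th root of the smoothing parameter of each node and an $r$-th root of the cotangent line at each marked point. We put $\M_{0,2}=B\mu_r$. The following facts are standard.
\begin{enumerate}
\item[(M1)] $\M_{g,n}$ is a smooth proper Deligne-Mumford stack with geometrically connected fibers. The fundamental group of $\M_{g,n}(\CC)$ is the mapping class group of the surface with $n$ boundary circles, modulo $r$-th powers of Dehn twists. The locus of smooth curves in $\M_{g,0}$ is the usual moduli stack $M_g$.
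\item[(M2)] Near a given curve there are \'etale coordinates that include one function $t_e$ for each node $e$. It vanishes where $e$ persists. For each dual graph, the gluing map $\prod_v\M_{g_v,n_v}\to\M_{g,n}$ is \'etale and surjective onto the normalization of the corresponding reduced stratum.
\item[(M3)] The forgetful map $\M_{g,n+k}\to\M_{g,n}$ is proper. Over smooth curves it is smooth with connected fibers. In suitable coordinates it pulls $t_e$ back to $\prod_{e'\in C_e}t_{e'}$, where $C_e$ is the chain of nodes that contracts to $e$. The sets $C_e$ are disjoint.
\end{enumerate}
The gluing, forgetful and permutation maps are defined over $\ZZ[1/2r,\zeta_{2r}]$.

A \emph{modular functor} consists of local systems $V_g(Y_1,\dots,Y_n)$ on the stacks $\M_{g,n}$, a trivialization of $V_0(\one,\one)$, and isomorphisms of three kinds.
\begin{itemize}
\item Permuting the marked points permutes the labels.
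\item $V_g(Y_1,\dots,Y_n,\one)$ is the pullback of $V_g(Y_1,\dots,Y_n)$.
\item The pullback along a gluing map is the direct sum, over all labellings of the new nodes, of the exterior products of the local systems of the pieces. Each node contributes a further constant line, dual to $V_0(Y,Y^*)$, which we omit from the notation.
\end{itemize}
The axioms are listed in \cite{Go1}. We need only that they are equalities between morphisms built from these isomorphisms by pullbacks, sums, tensor products and duals. So the definition also makes sense for $\ell$-adic local systems, over any $\ZZ[1/2r\ell,\zeta_{2r}]$-algebra.

\begin{theorem}\label{t:rigid}
Over $\CC$ the following hold.
\begin{enumerate}
\item The state spaces of Theorem~\ref{t:tvrt} form a modular functor $V$. All its local systems are semisimple.
\item There are finitely many isomorphism classes of modular functors with the same labels and ranks as $V$. Let $h$ be their number.
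\item Let $T$ be the group of automorphisms of $V$ that multiply $V_g(Y_1,\dots,Y_n)$ by $\prod_i\delta(Y_i)$, for a function $\delta\colon\Irr(Z(\C))\to\CC^\times$ with $\delta(\one)=1$. Then $A=\Aut(V)/T$ is finite.
\end{enumerate}
\end{theorem}

Part (1) is in \cite[Chapter 5]{BK} and \cite{Go1,Go2}. By \cite{Go1}, which uses \cite{BK,EP}, modular functors embed fully faithfully in ribbon fusion categories. Thus (2) and (3) are Ocneanu rigidity for categories and for functors \cite[Theorems 2.28, 2.31]{ENO}. Note that $T$ acts trivially on $V_g$, the space of a closed surface.

The category $Z(\C)$ is defined over a number field \cite{ENO}. In bases adapted to a pants decomposition, every mapping class acts by a product of sums of tensor products of finitely many fixed matrices \cite[Chapter 5]{BK}. Choose a prime $\ell$ at which these matrices and their inverses are integral, and an isomorphism $\CC\cong\Ql$. Then there is a single finite extension $E$ of $\QQ_\ell$ over which all the representations preserve lattices. From now on we regard $V$ as a modular functor with $\ell$-adic coefficients over $\overline{\QQ}$. Let $k_E$ be the residue field of $E$, let $d$ be the largest rank of a $V_0(Y_1,\dots,Y_n)$ with $n\le4$, and put
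\begin{equation}\label{e:N}
N=2r\ell\,|\GL_d(k_E)|.
\end{equation}

Finally, we recall Grothendieck's proper base change theorem for coverings.

\begin{theorem}[{\cite[XII.5.9]{SGA4}}]\label{t:pbc}
Let $\X$ be proper over a henselian local ring. Restriction to the closed fiber is an equivalence on finite \'etale coverings, and hence on $\ell$-adic local systems.
\end{theorem}

The reference treats schemes. Our stacks admit finite surjections from proper schemes, and the statement for them follows by descent.

\section{Degeneration}\label{s:degeneration}

Fix a prime $p\nmid N$ and an embedding $\overline{\QQ}\subset\Qp$. Let $\OO$ be the valuation ring of $\Qp$. It is henselian, with residue field $\Fp$. In sections 2 to 4 all stacks are over $\OO$. The generic fiber of $\X$ is written $\X[1/p]$, so that $V$ is a family of local systems on the stacks $\M_{g,n}[1/p]$.

\begin{definition}
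Let $y$ be a geometric point of the special fiber of $\X$. The \emph{ball} at $y$ is the generic fiber of the strict localization of $\X$ at $y$. A local system on $\X[1/p]$ is \emph{good} if it is trivial on every ball.
\end{definition}

Goodness is clearly preserved by pullbacks, direct sums, direct summands and tensor products. We call a stack of finite presentation \emph{monomial} if it is, \'etale locally, a reduced union of coordinate subspaces of an affine space over $\OO$. These subspaces are its \emph{branches}. Smooth stacks are monomial.

\begin{lemma}\label{l:good}
Let $\X$ be monomial and let $W$ be a local system on $\X[1/p]$.
\begin{enumerate}
\item $W$ is good if and only if it extends to a local system on $\X$. Restriction of local systems from $\X$ to $\X[1/p]$ is fully faithful.
\item If $W$ is trivial on the balls of all branches, then $W$ is good.
\item Suppose that $\X$ is smooth with connected special fiber. If $W$ is trivial on one ball, or if all finite quotients of its monodromy group have order prime to $p$, then $W$ is good.
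\end{enumerate}
\end{lemma}
\begin{proof}
See Section~\ref{s:appendix}.
\end{proof}

We now set up the degeneration. Fix $n,k\ge1$ with $2g-2+n>0$, and a local system
\[
W=V_g(Y_1,\dots,Y_{n+k}).
\]
Let $x\in\M_{g,n}(\OO)$ be a totally degenerate curve, that is, a union of three-pointed lines. Let $S$ be the strict localization of $\M_{g,n}$ at the reduction of $x$. Then $x$ factors through $S$, where it is cut out by the equations $t_e=0$. Let $\eta$ be the generic point of $S$, let $\bar\eta$ be a geometric point over it, and put
\[
\X=\M_{g,n+k}\times_{\M_{g,n}}S .
\]
Choose a point of $\M_{0,k+2}(\OO)$ and glue it to the $n$-th marked point, so that this point and the $k$ new ones lie on the attached sphere. This defines a section $\sigma\colon S\to\X$. By the gluing axiom,
\begin{equation}\label{e:section}
\sigma^*W=\bigoplus_{Y}V_g(Y_1,\dots,Y_{n-1},Y)\otimes H_Y,
\qquad H_Y=\Hom(Y,Y_n\otimes\dots\otimes Y_{n+k}),
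\end{equation}
where the factors $H_Y$ are constant.

Two groups act on the stalk of $W$ at $\sigma(\bar\eta)$. One is $\Pi=\pi_1(\X_{\bar\eta},\sigma)$, which moves the $k$ new points around the surface. The other is $G=\Gal(\bar\eta/\eta)$, which acts through $\sigma$. The group $G$ normalizes $\Pi$, and together they generate $\pi_1(\X_\eta,\sigma)$. Since $S$ is normal, $G$ surjects onto the fundamental group of the ball $S[1/p]$.

\begin{proposition}\label{p:key}
Assume that all local systems $V_0$ with at most $k+3$ labels are good.
\begin{enumerate}
\item The actions of $G$ and $\Pi$ on the stalk of $W$ commute.
\item If $G$ acts trivially on this stalk, then $W$ is good.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\X_x$ be the fiber of $\X$ over the $\OO$-point $x$. By (M3) it is locally given by the equations
\[
\prod_{e'\in C_e}t_{e'}=0,\qquad e \text{ a node of } x,
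\]
in disjoint sets of coordinates. So it is monomial, and a branch is obtained by choosing one $e'$ in each $C_e$. This is a branch of a boundary stratum of $\M_{g,n+k}$. The dual graph of that stratum is the trivalent graph of $x$ with the $k$ new points distributed among its vertices. Each vertex therefore has genus $0$ and at most $k+3$ special points. By the gluing axiom and our assumption, the pullback of $W$ along the gluing map of this stratum is good. By (M2), $W$ is trivial on the balls of the branch. Lemma~\ref{l:good}(1) and (2) now show that the restriction of $W$ to $\X_x[1/p]$ extends to a local system on $\X_x$.

The stacks $\X$ and $\X_x$ are proper over the henselian schemes $S$ and $\Spec\OO$, and they have the same closed fiber. By Theorem~\ref{t:pbc}, this local system extends to a local system $W'$ on all of $\X$. By construction,
\[
W\cong W'\quad\text{on }\X_x[1/p].
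\]

We apply Theorem~\ref{t:pbc} once more, now in characteristic $0$. Let $S'$ be the strict localization of $S$ at the point $x(\Spec\Qp)$. Both $W$ and $W'$ are defined on $\X\times_SS'$, and they are isomorphic on its closed fiber, which is $\X_x[1/p]$. Hence they are isomorphic on $\X\times_SS'$. The point $\bar\eta$ lifts to $S'$, so
\begin{equation}\label{e:compare}
W\cong W'\quad\text{on }\X_{\bar\eta}.
\end{equation}

Use \eqref{e:compare} to identify the stalks at $\sigma(\bar\eta)$, and let $\rho,\rho'$ be the two resulting representations of $\pi_1(\X_\eta,\sigma)$. They agree on $\Pi$. Moreover $\rho'$ is trivial on $G$, because $\sigma^*W'$ is a local system on the strictly henselian scheme $S$. For $\gamma\in G$ and $c\in\Pi$ we have $\gamma c\gamma^{-1}\in\Pi$, and therefore
\[
\rho(\gamma)\rho(c)\rho(\gamma)^{-1}=\rho'(\gamma c\gamma^{-1})=\rho'(c)=\rho(c).
\]
This proves (1).

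If $\rho$ is also trivial on $G$, then $\rho=\rho'$, so $W\cong W'$ on $\X_\eta$. Take a ball of $\X$ at a point of its closed fiber. It is also a ball of $\M_{g,n+k}$, it is normal and irreducible, and its generic point maps to $\X_\eta$. Since $W'$ is trivial on it, so is $W$. Lemma~\ref{l:good}(3) gives (2).
\end{proof}

\section{Sphere}\label{s:sphere}

The choice of $N$ is used only in the following proof, and only for spheres with at most four marked points.

\begin{theorem}\label{t:sphere}
All the local systems $V_0(Y_1,\dots,Y_n)$ are good.
\end{theorem}

\begin{proof}
For $n\le4$ the monodromy group lies in $\GL_d(\OO_E)$. This is an extension of $\GL_d(k_E)$ by a pro-$\ell$ group. By \eqref{e:N} and Lemma~\ref{l:good}(3), these local systems are good.

Suppose the theorem holds for $n\ge4$ labels, and let $W$ have $n+1$ labels. By the previous paragraph, Proposition~\ref{p:key} applies with $g=0$ and $k=1$. By \eqref{e:section}, $\sigma^*W$ is a sum of local systems with $n$ labels. These are good, so they are trivial on the ball $S[1/p]$, and $G$ acts trivially. Hence $W$ is good by Proposition~\ref{p:key}(2).
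\end{proof}

The assumption of Proposition~\ref{p:key} is now satisfied for every $k$.

\section{Surgery}\label{s:surgery}

An induction on the number of marked points cannot change the genus. To reach closed surfaces we use part (1) of Proposition~\ref{p:key}, together with two properties of the TQFT.

Let $g\ge2$. In the setting of section~\ref{s:degeneration}, take $n=1$, $Y_1=\one$ and $k=4g$. The summand $Y=\one$ of \eqref{e:section} is $V_g(\one)\otimes H_\one$. So a vector $w\in H_\one$ and a covector $w'\in H_\one^*$ give morphisms of local systems
\[
i_w\colon V_g(\one)\to\sigma^*W,\qquad p_{w'}\colon\sigma^*W\to V_g(\one).
\]
For $c\in\Pi$ we obtain an operator on the stalk of $V_g(\one)$ at $\bar\eta$:
\begin{equation}\label{e:operator}
p_{w'}\circ\rho(c)\circ i_w .
\end{equation}
It creates $k$ particles from the vacuum, moves them around the surface, and annihilates them.

\begin{lemma}\label{l:span}
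As the labels $Y_2,\dots,Y_{k+1}$ and the elements $w,w',c$ vary, the operators \eqref{e:operator} span all endomorphisms of the stalk of $V_g(\one)$.
\end{lemma}
\begin{proof}
See Section~\ref{s:appendix}.
\end{proof}

That lemma comes from the Reshetikhin-Turaev description of the theory. The next one comes from the Turaev-Viro description.

\begin{lemma}\label{l:vector}
$V_g$ contains a nonzero vector fixed by $\Mod_g$.
\end{lemma}
\begin{proof}
See Section~\ref{s:appendix}.
\end{proof}

\begin{theorem}\label{t:good}
For every prime $p\nmid N$, all the local systems $V_g(Y_1,\dots,Y_n)$ are good.
\end{theorem}

\begin{proof}
Let $g\ge2$. The maps $i_w$ and $p_{w'}$ are morphisms of local systems on $S[1/p]$, so they commute with $G$. By Theorem~\ref{t:sphere} and Proposition~\ref{p:key}(1), $\rho(c)$ commutes with $G$ as well. Thus $G$ commutes with every operator \eqref{e:operator}. By Lemma~\ref{l:span}, it acts on the stalk of $V_g(\one)$ by scalars.

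The vector of Lemma~\ref{l:vector} is a nonzero global section of $V_g$ over $\M_{g,0}[1/p]$. Its pullback to $\M_{g,1}[1/p]$ is a nonzero section of $V_g(\one)$, and $G$ fixes it. So the scalars are equal to $1$. Hence $V_g(\one)$ is trivial on the ball $S[1/p]$, and it is good by Lemma~\ref{l:good}(3).

Over smooth curves the map $\M_{g,1}\to\M_{g,0}$ is smooth, so it has sections \'etale locally. Along such a section $V_g(\one)$ pulls back to $V_g$. Therefore $V_g$ is trivial on some ball, and it is good.

It remains to treat $g\ge1$ and $n\ge1$. Gluing two surfaces along all their marked points gives a map
\[
\M_{g,n}\times\M_{g,n}\to\M_{2g+n-1,0},\qquad 2g+n-1\ge2.
\]
The pullback of $V_{2g+n-1}$ is good. It contains
\[
V_g(Y_1,\dots,Y_n)\boxtimes V_g(Y_1^*,\dots,Y_n^*)
\]
as a direct summand, and the two factors have the same rank. Restrict to $\M_{g,n}\times\{b\}$ for an $\OO$-point $b$. If the rank is not zero, this exhibits $V_g(Y_1,\dots,Y_n)$ as a direct summand of a good local system.
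\end{proof}

\section{Frobenius}\label{s:frobenius}

By Theorem~\ref{t:pbc}, local systems on $\M_{g,n}\otimes\Fp$ are the same as local systems on $\M_{g,n}\otimes\OO$. By Lemma~\ref{l:good}(1), these are the same as good local systems on the generic fiber. The same is true for products of these stacks, and the equivalences commute with pullbacks, sums, tensor products and duals. Hence modular functors over $\Fp$ embed fully faithfully in modular functors over $\Qp$, and the image consists of those whose local systems are all good.

By Theorem~\ref{t:good}, $V$ is in this image. We denote the corresponding modular functor over $\Fp$ by $\Vb$. It has the same monodromy groups and the same automorphism group as $V$.

Let $\phi$ be Euler's function, and define integers that do not depend on $p$:
\[
f_1=\phi(2r)\,h!,\qquad m=|A|\,|\Aut A|,\qquad f=f_1m.
\]

\begin{lemma}\label{l:frobenius}
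Let $\Fr$ be the Frobenius relative to $\FF_{p^{f_1}}$. There is an isomorphism of modular functors $\Phi\colon\Fr^*\Vb\to\Vb$. The Weil structure that it induces on $\Vb_g$ over $\FF_{p^f}$ is independent of the choice of $\Phi$.
\end{lemma}

\begin{proof}
The field with $p^{\phi(2r)}$ elements contains $\zeta_{2r}$, so the gluing, forgetful and permutation maps are defined over it. Pullback by its Frobenius therefore permutes the isomorphism classes of modular functors over $\Fp$ with the ranks of $\Vb$. By the embedding above and Theorem~\ref{t:rigid}(2), there are at most $h$ such classes. The $h!$-th power of this permutation is the identity, which gives $\Phi$.

Any other choice has the form $a\Phi$ with $a\in\Aut(\Vb)$. Let $\theta$ be the automorphism $a\mapsto\Phi\circ\Fr^*(a)\circ\Phi^{-1}$ of $\Aut(\Vb)$. It fixes the elements of $T$, so it acts on $A$. The $m$-th iterates of $a\Phi$ and $\Phi$ differ by
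\[
a\,\theta(a)\cdots\theta^{m-1}(a).
\]
The group $A\rtimes\Aut A$ has order $m$, so in it we have $(a\theta)^m=\theta^m=1$. Thus the displayed product is trivial in $A$. It lies in $T$, which acts trivially on $\Vb_g$.
\end{proof}

Let $\mathcal U\subset\Ql^\times$ be the group of algebraic numbers that are units at all primes not dividing $p$ and have absolute value $1$ in every complex embedding. We use the following theorem of Lafforgue \cite[VII.6, VII.7]{La}, in the form proved for stacks by Zheng \cite{Zh}. If a lisse $\Ql$-sheaf on a connected smooth stack of finite type over a finite field of characteristic $p$ is irreducible and has determinant of finite order, then all its Frobenius eigenvalues lie in $\mathcal U$.

\begin{lemma}\label{l:pure}
For $g\ge2$, all Frobenius eigenvalues of $\Vb_g$ lie in $\mathcal U$.
\end{lemma}

\begin{proof}
The group $\mathcal U$ contains all roots of its elements, so $Q=\Ql^\times/\mathcal U$ is a $\QQ$-vector space. To an eigenvalue $\alpha$ of Frobenius at a point over the extension of degree $j$ of $\FF_{p^{f_1}}$, we attach its \emph{class} $[\alpha]/j\in Q$. The class does not change when the field of the point is enlarged.

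Consider one of the local systems $U=\Vb_g(Y_1,\dots,Y_n)$, with the Weil structure given by $\Phi$. Geometrically it is semisimple, by Theorem~\ref{t:rigid}(1). After a finite extension of the ground field we can therefore write
\[
U=\bigoplus_iU_i\otimes L_i .
\]
Here the $U_i$ are geometrically irreducible Weil sheaves, and each $L_i$ is a vector space with a Frobenius operator. The geometric monodromy group of $U_i$ is topologically generated by Dehn twists, whose orders divide $r$. So the determinant of $U_i$ has finite order geometrically. After twisting $U_i$ by a constant character, and $L_i$ by the inverse character, the determinant has finite order. Then $U_i$ is an \'etale sheaf \cite[1.3.14]{De}, and all its eigenvalues have class $0$.

Decomposing each $L_i$ according to the classes of its eigenvalues gives a decomposition of local systems
\[
U=\bigoplus_{u\in Q}U^u .
\]
At every point, the stalk of $U^u$ is the sum of the generalized eigenspaces of class $u$. This description shows that the decomposition is compatible with pullbacks, tensor products and duals. It is also preserved by the structure isomorphisms of $\Vb$, since they commute with $\Phi$.

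Hence every homomorphism $\chi\colon Q\to\Ql^\times$ defines an automorphism $a_\chi$ of $\Vb$, which acts on each $U^u$ by $\chi(u)$. The map $\chi\mapsto a_\chi$ is a homomorphism. Its source is divisible, so its image in the finite group $A$ is trivial. Thus every $a_\chi$ lies in $T$ and acts trivially on $\Vb_g$. Since the homomorphisms $\chi$ separate the points of $Q$, only the class $u=0$ occurs in $\Vb_g$.
\end{proof}

In particular the eigenvalues are $\ell$-adic units, so $\Vb_g$ is an \'etale sheaf over $\FF_{p^f}$ \cite[1.3.14]{De}.

\begin{definition}
Let $q$ be a power of $p^f$, and let $X$ be a smooth projective geometrically connected curve of genus $g\ge2$ over $\FF_q\subset\Fp$. We set
\[
Z_{TV,\C}(X)=\tr\bigl(\Fr_q\,\big|\,(\Vb_g)_X\bigr),
\]
the trace of geometric Frobenius on the stalk at the point $X\in M_g(\FF_q)$.
\end{definition}

This number depends only on $X$, on $Z(\C)$, and on the embeddings of $\overline{\QQ}$ in $\Qp$ and $\Ql$ fixed above. We can now state the main theorem.

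\begin{theorem}\label{t:main}
Let $\C$ be a spherical fusion category. For all but finitely many primes $\ell$ there are integers $N$ and $f$ such that the following hold for every prime $p\nmid N$.
\begin{enumerate}
\item The modular functor of $Z_{TV,\C}$, in all genera and with all labels, is the lift of an $\ell$-adic modular functor in characteristic $p$. The latter has a Frobenius structure over $\FF_{p^f}$, which is canonical on closed surfaces.
\item For every curve $X$ as in the definition, the eigenvalues of Frobenius on $(\Vb_g)_X$ are algebraic numbers, integral away from $p$, all of whose complex conjugates have absolute value $1$. In particular, $|Z_{TV,\C}(X)|\le\dim V_g$ in every complex embedding.
\item For every $g\ge2$ and $\varphi\in\Mod_g$, there are curves $X_1,X_2,\dots$ of genus $g$ over finite extensions of $\FF_{p^f}$ such that
\[
Z_{TV,\C}(X_j)\longrightarrow Z_{TV,\C}(M_\varphi)\quad\text{in }\Ql .
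\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is Theorem~\ref{t:good} together with Lemma~\ref{l:frobenius}. Part (2) is Lemma~\ref{l:pure}.

For (3), let $H$ be the scheme of tricanonically embedded smooth curves of genus $g$ over $\FF_{p^f}$. It is smooth and geometrically connected. The map $H\to M_g$ is smooth and surjective with connected fibers, and $M_g$ is dense in $\M_{g,0}$. So $H\to\M_{g,0}$ is surjective on geometric fundamental groups. Let $K$ be the image of $\pi_1(H)$ in the automorphism group of a stalk of $\Vb_g$. It is a compact group that contains the geometric monodromy group. In particular it contains the operator by which $\varphi$ acts, whose trace is $Z_{TV,\C}(M_\varphi)$. By the Chebotarev density theorem, the Frobenius elements of closed points of $H$ are dense in $K$. Their traces are of the form $Z_{TV,\C}(X)$, and the trace is continuous.
\end{proof}

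The theorem applies to every Reshetikhin-Turaev theory, whether or not it is a Turaev-Viro theory.

\begin{corollary}\label{c:rt}
Let $\B$ be a modular category, choose $\ell$ and $N$ for $\C=\B$, and let $p\nmid N$ and $g\ge2$.
\begin{enumerate}
\item The projective representation of $\Mod_g$ defined by $Z_{RT,\B}$ factors through $\pi_1(M_g\otimes\Fp)$.
\item Let $X$ be any smooth projective curve of genus $g$ over $\Fp$, and let $B$ be a simple object of $\B$. Consider the projective representation of the surface group obtained by pushing a point labelled $B$ around the surface. For any lift of $X$ to $\OO$, it factors through the specialization map to $\pi_1(X)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $Z(\B)\simeq\B\boxtimes\B^{\mathrm{rev}}$ \cite{Mu}, and the state spaces of $\B^{\mathrm{rev}}$ are dual to those of $\B$. So $V_g$ is the space of endomorphisms of the state space of $\B$, with the conjugation action. The conjugation representation of a projective linear group is faithful, and (1) follows from Theorem~\ref{t:good}.

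In the same way, the conjugation action in (2) is the action on $V_g(Y)$ for $Y=B\boxtimes B^*$. This object has trivial twist, so over smooth curves $V_g(Y)$ descends from $\M_{g,1}$ to the universal curve. By Theorem~\ref{t:good}, its restriction to the generic fiber of the lift of $X$ extends to the whole lift. Now apply Theorem~\ref{t:pbc}.
\end{proof}

\begin{example}
Let $\B$ be the $SO(3)$ category at a root of unity of prime order at least $5$, and let $\ell$ be unramified. Detcherry, Godfard and Santharoubane \cite{DGS} show that the projective representation is surjective modulo such primes. For large $g$, its image is then a group $PSL_n$ or $PSU_n$ over a finite field, where $n$ is the dimension of the state space. For fixed $p$ the order of this group is divisible by $p$ once $g$ is large. Grothendieck's theorem then says nothing about the corresponding covering of $M_g$. By Corollary~\ref{c:rt}, it has good reduction at every $p\nmid N$.
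\end{example}

\section{Appendix: Some Proofs}\label{s:appendix}

\subsection*{Proof of Lemma~\ref{l:good}}
Choose a lattice and reduce it modulo powers of $\ell$. It is then enough to treat finite local systems.

Fix a point $y$ of the special fiber. Each branch through $y$, and each intersection of such branches, is smooth over $\OO$. So its ball is nonempty and irreducible. The ball of $\X$ at $y$ is the union of the balls of the branches, and all of these contain the ball of the intersection of all the branches. In particular, the ball of $\X$ is connected.

To prove (2), choose a geometric point $b$ in this smallest ball. A vector in the stalk $W_b$ extends uniquely to a section over the ball of each branch. Two of these sections agree on the intersection of their domains, because that intersection is connected and contains $b$. Sections of \'etale sheaves glue along finite closed covers, so $W$ is trivial on the ball of $\X$.

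For (1), let $j\colon\X[1/p]\to\X$ be the inclusion. Since all balls are nonempty and connected, $j_*j^*L=L$ for every local system $L$ on $\X$. Applied to sheaves of homomorphisms, this gives full faithfulness. A local system on $\X$ is trivial on strict localizations, so its restriction is good. Conversely, let $W$ be good. By a limit argument, every point of the special fiber has an \'etale neighborhood $U$ such that $W$ is constant on $U[1/p]$. Then $j_*W$ is constant on $U$, so it is a local system extending $W$.

For (3), descend $\X$ to a smooth stack over the ring of integers of a finite extension $L$ of $\QQ_p$, and descend the Galois covering that trivializes $W$ to its generic fiber. Suppose that $W$ is trivial on one ball. After enlarging $L$, the covering splits on the corresponding ball over $L$. The special fiber is irreducible, so its generic point lies in the image of every strict localization at a point of that fiber. Hence the normalization of $\X$ in the covering is \'etale over this generic point.

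Suppose instead that the Galois group has order prime to $p$. Then the ramification at the generic point of the special fiber is tame. By Abhyankar's lemma it disappears after enlarging $L$.

In both cases the normalization is \'etale in codimension one. By the Zariski-Nagata purity theorem \cite[X.3]{SGA1} it is \'etale everywhere, so $W$ extends to $\X$.

\subsection*{Proof of Lemma~\ref{l:span}}
Over the locus of smooth curves in characteristic $0$, the map $\M_{g,k+1}\to\M_{g,1}$ is smooth and proper and has the section $\sigma$. This locus is connected. So the statement does not depend on the geometric point at which it is checked, and we may check it at a complex curve $\Sigma$.

There the marked point labelled $\one$ plays no role, and every framed pure braid on $k$ strands in $\Sigma$ is represented by an element $c$. The modular functor of $Z(\C)$ is the one underlying $Z_{RT,Z(\C)}$ \cite[Chapter 5]{BK}. So, up to a nonzero factor, \eqref{e:operator} is the operator that this TQFT assigns to the following ribbon graph in $\Sigma\times I$. A coupon $w$ at the bottom emits $k$ strands, the strands follow the braid, and a coupon $w'$ at the top absorbs them.

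We first show that operators of ribbon graphs in $\Sigma\times I$ span $\End(V_g)$. The space $V_g$ and its dual are spanned by the vectors of handlebodies containing ribbon graphs \cite{Tu}. So $\End(V_g)$ is spanned by the operators of cobordisms that are disjoint unions of two such handlebodies. Taking the connected sum of the two components multiplies the operator by a nonzero constant. The resulting connected cobordism has the same boundary as $\Sigma\times I$, so it is obtained from $\Sigma\times I$ by surgery on a framed link. By the surgery formula, its operator is a linear combination of operators of ribbon graphs in $\Sigma\times I$.

Next, write $\Sigma$ as the union of a disk $D$, $2g$ disjoint bands attached to $D$, and a second disk. Any ribbon graph in $\Sigma\times I$ can be moved off the second disk. By semisimplicity, the strands that pass through the $j$-th band can be fused into a single strand with a simple label $Z_j$. What remains over $D$ is a single coupon. Hence every graph is a linear combination of graphs with one coupon and one strand in each band.

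Such a graph has the form described above, with $k=4g$. Let $w$ create the $2g$ pairs $(Z_j,Z_j^*)$ by coevaluation. Let the braid carry the strand $Z_j$ once around the $j$-th band, for $j=1,\dots,2g$ in turn. All crossings over $D$ can be absorbed into the coupon $w'$, which is arbitrary.

\subsection*{Proof of Lemma~\ref{l:vector}}
By \cite{Ki}, the Turaev-Viro space $V_g$ is canonically isomorphic to the space of string-nets of $\C$ on $\Sigma$, that is, of $\C$-colored graphs on $\Sigma$ modulo local relations. Mapping classes act by moving the graphs, so the empty graph is invariant. We must check that it is not zero.

Remove a point from $\Sigma$, so that the surface retracts onto a bouquet of $2g$ circles. Its string-net space is a direct sum indexed by the colorings of these circles by simple objects of $\C$. By \cite{Ki}, $V_g$ is identified with the image of the projector that inserts
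\[
\frac{1}{\mathcal D^2}\sum_{x\in\Irr(\C)}d_x\cdot(\text{a loop colored } x \text{ around the puncture}),
\qquad \mathcal D^2=\sum_xd_x^2 .
\]
Apply this projector to the empty graph, and take the component in which every circle is colored by $\one$. The loop runs twice along each of the $2g$ circles. Projecting each of these pairs of strands to $\one$ gives a factor $d_x^{-1}$, and leaves one contractible loop, whose value is $d_x$. So the component is
\[
\frac{1}{\mathcal D^2}\sum_{x\in\Irr(\C)}d_x^{\,2-2g}.
\]
Each $d_x^2$ is a positive real number \cite[Theorem 2.3]{ENO}, so this is not zero.

\end{document}
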